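# Thompson's groups are combable, and $V$ is not quasi-isometric to $F$ or $T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Thompson's groups $F$ and $T$ have synchronous combings by quasi-geodesics. This determines their Dehn functions in every dimension. The group $V$ is also synchronously combable. It does not coarsely embed in $F$ or $T$, so it is quasi-isometric to neither. Its Dehn function is at most $n^2(\log n)^2$.

## 1. Introduction

Burillo, Cleary, Stein and Taback [BCST] showed that word length in $T$, as in $F$, is comparable to the number of carets in a reduced tree pair diagram. We use this estimate to address two questions about the resulting geometry. Does it satisfy the fellow-traveller condition of automatic groups? Does it distinguish the three Thompson groups?

Write $\operatorname{dist}$ for a word metric. A *combing* of a finitely generated group $G$ is a family of paths $\sigma_g:\mathbb N\to G$, with $\sigma_g(0)=1$ and $\sigma_g(t)=g$ for all $t$ beyond some time $\ell_g$, such that for some constant $K$
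$$\operatorname{dist}(\sigma_g(s),\sigma_h(t))\le K(\operatorname{dist}(g,h)+|s-t|).$$
Thus our combings are synchronous and bounded. A combing is *quasi-geodesic* if also
$$|s-t|\le K\operatorname{dist}(\sigma_g(s),\sigma_g(t))+K\qquad(s,t\le \ell_g).$$
Every automatic group has a quasi-geodesic combing [E+].

### Previous results

Whether $F$ is automatic is a long-standing question; see [Be, §1.5]. Funar and Kapoudjian [FK] proved that $T$ is *asynchronously* combable. The group $F$ has a tame combing [CHST] and is 1-counter graph automatic [ET]. None of these results gives synchronous fellow travelling.

The Dehn functions of $F$ and $T$ are quadratic, by Guba [G2] and Migliorini [Mi]. The same is conjectured for $V$, where Guba's bound $n^{11}$ [G1] was recently improved to $n^6$ by Lorrain [Lo]. Zaremsky asked whether the higher Dehn functions of $F,T,V$ are Euclidean. Weis [We], who records this question, proved polynomial upper bounds.

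To our knowledge, no two of $F,T,V$ had been distinguished up to quasi-isometry.

### New results

**Theorem A.** *The groups $F$ and $T$ have quasi-geodesic combings. The group $V$ has a combing.*

**Corollary B.** *For every $k\ge1$, the $k$-dimensional Dehn functions of $F$ and $T$ are equivalent to $n^{(k+1)/k}$. All asymptotic cones of $F$ and $T$ are contractible.*

This answers Zaremsky's question for $F$ and $T$. Theorem A also shows that a quasi-geodesically combable group can be torsion-free of infinite cohomological dimension, as $F$ is, or contain an infinite torsion subgroup, as $T$ does.

**Theorem C.** *Let $G$ be a finitely generated group that embeds quasi-isometrically in $L^1$, such as $F$ or $T$. Then every Lipschitz map $V\to G$ has fibres of unbounded size. In particular, $V$ does not coarsely embed in $F$ or $T$, and is quasi-isometric to neither.*

*Moreover, suppose $\Phi:V\to L^1$ is Lipschitz and $\|\Phi(g)-\Phi(h)\|\ge\omega(\operatorname{dist}(g,h))$ with $\omega$ nondecreasing. Then $\omega(r)=O(r/\log r)$, and this rate is attained.*

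**Theorem D.** *The Dehn function of $V$ is $O(n^2(\log n)^2)$.*

Since $V$ is not hyperbolic, the exponent $2$ is optimal. We do not decide whether the logarithms are needed, whether $F$ and $T$ are quasi-isometric, or whether any of the three groups is automatic.

### Method and quoted facts

To comb $F$, we build an element's tree from left to right, keeping the finished subtrees in a list. Time changes one end of this list, while multiplication by a generator changes the other. The main task is to bracket the list so that both changes have bounded cost. Sections 3 and 4 do this.

The construction is inspired by real-time double-ended queues, especially the recursive slowdown of Kaplan and Tarjan [KT], and by multi-finger search trees [DILO]. The metric in Section 2 and the complex in Section 8 come from Farley's work [Fa]. The use of a spectral gap to obstruct $L^1$ embeddings goes back to [LLR].

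Let $N(g)$ be the number of carets in either tree of the reduced diagram of $g$. Besides the basic theory in [CFP], we use the following facts.

1. In $F$ and $T$, word length is comparable to $N$ [BCS, BCST].
2. In $V$, we have $N(g)=O(|g|)$ and $|g|=O(N(g)\log(N(g)+2))$ [Bi].
3. The Dehn function of $F$ is quadratic [G2].
4. A group with a quasi-geodesic combing has type $F_\infty$ [E+], and its $k$-dimensional Dehn function is $O(n^{(k+1)/k})$ [BD, Federer–Fleming inequality for groups].
5. Higher Dehn functions do not increase on passing to a quasi-retract [AWP].

Unless stated otherwise, implied constants depend only on fixed finite presentations.

## 2. Charts and forests

Let $\mathcal C=\{0,1\}^{\mathbb N}$, ordered lexicographically. For a finite binary word $u$, let $[u]$ be the map $x\mapsto ux$. These maps are *standard*, and their images are *cylinders*.

A *chart* is an injective map $A:\mathcal C\to\mathcal C$ such that $A\circ[w]$ is standard for all sufficiently long $w$. The charts $A\circ[w]$ are the *nodes* of $A$. They form an infinite binary tree, in which $Z$ has children $Z\circ[0]$ and $Z\circ[1]$. We say that a chart *contains* a point if its image does.

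The group $V$ consists of the bijective charts. The subgroups $F$ and $T$ consist of those preserving the order and the cyclic order, respectively. The number of nonstandard nodes of $g$ is $N(g)$.

If $A$ and $B$ have disjoint images, their *product* $(A\,B)$ is the chart with children $A,B$. Empty factors are omitted. A *bracketing* of a list $A_1,\dots,A_k$ is an iterated product in that order. It has $k-1$ *added nodes*, which are not nodes of any $A_i$. The *comb* is the bracketing $(A_1(A_2(\cdots A_k)))$. Two bracketings of the same list differ by precomposition with an element of $F$.

A *forest* $\mathbf A$ is a finite set of charts with disjoint images, called its trees. Let $S(\mathbf A)$ be the set of all their nodes, and put
$$d(\mathbf A,\mathbf B)=|S(\mathbf A)\,\triangle\, S(\mathbf B)|.$$
For $g\in V$, the sets $S(g)\setminus S(1)$ and $S(1)\setminus S(g)$ correspond to the carets of the two trees in the reduced diagram. By left invariance,
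$$d(g,h)=2N(g^{-1}h).$$
Hence $d$ is bi-Lipschitz to the word metric on $F$ and on $T$. On $V$, a bound on either of $d$ and $\operatorname{dist}$ gives a bound on the other. The map $g\mapsto \mathbf 1_{S(g)}-\mathbf 1_{S(1)}$ embeds $(V,d)$ isometrically in $\ell^1$.

Let $P$ be a finite set of standard charts with disjoint images, which we call *letters*. A *term* is an iterated product of distinct letters. Mark the point $u0^\infty$ for each $[u]\in P$. Define the *restriction* $A|P$ of a chart recursively:

- If $A$ contains no marked point, $A|P$ is empty.
- If $A$ contains only the marked point of $[u]$, then $A|P=[u]$.
- Otherwise, $A|P$ is the product of the restrictions of the children of $A$.

Restriction fixes terms in $P$ and takes increasing charts to increasing charts. Restricting a term to a subset of $P$ deletes the other letters. Forests are restricted tree by tree.

**Lemma 2.1.** *If $\mathbf A$ and $\mathbf B$ have the same total image, then $d(\mathbf A|P,\mathbf B|P)\le d(\mathbf A,\mathbf B)$.*

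*Proof.* The two restrictions use the same letters. Every other subterm of $\mathbf A|P$ equals $Z|P$ for some $Z\in S(\mathbf A)$. If $Z\in S(\mathbf B)$, it is also a subterm of $\mathbf B|P$. The same holds with $\mathbf A$ and $\mathbf B$ exchanged. ∎

## 3. Bracketings that are stable at both ends

Take formal letters $e_i$ for $i\in\mathbb Z$. Let $\mathcal B(a,b)$ be the set of bracketings of $e_a,\dots,e_{b-1}$. If $a\ge b$, it consists of the empty bracketing.

For bracketings $X,Y$ of possibly different intervals, let $\partial(X,Y)$ count the non-letter subterms occurring in exactly one of them.

**Lemma 3.1.** *There are constants $c\ge6$ and $p\ge1$, independent of $a,b$, with the following properties.*

*(a) Any $X,Y\in\mathcal B(a,b)$ are joined in $\mathcal B(a,b)$ by at most $c\,\partial(X,Y)$ steps, each of size at most $6$.*

*(b) Let $\gamma$ map the boundary cycle of the grid $\{0,\dots,M\}^2$ to $\mathcal B(a,b)$. Suppose its steps have size at most $10$, and at most $\ell$ of them are nonzero, where $\ell\ge2$ and $M\ge\ell^p$. Then $\gamma$ extends over the grid with adjacent values at distance at most $c$.*

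*Proof.* We may assume $a<b$. Substitute for the letters, in order, standard charts whose images partition $\mathcal C$. This embeds $\mathcal B(a,b)$ isometrically in $(F,d)$. By Lemma 2.1 its image is a 1-Lipschitz retract, so it suffices to construct the paths and extensions in $F$.

Part (a) follows from Fact 1, since the generators $x_0,x_1$ have at most three carets.

For (b), take a finite presentation of $F$ on the generators $\{g:0<d(1,g)\le10\}$. Include the words $ss^{-1}$ as relators, and close the relators under inversion and cyclic permutation. By Fact 3, the word read along $\gamma$ can be reduced to the empty word by $O(\ell^2)$ insertions and deletions of relators. The intermediate words have length $O(\ell^2)$. For $p$ large enough, we can pad them all to length $4M$ with identity letters.

Moving one identity letter to any other position changes the value of each prefix by at most one generator. Exchanging a relator with a block of identity letters changes each prefix by a bounded amount. Each insertion or deletion takes boundedly many such operations.

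We obtain loops $\gamma_0=\gamma,\gamma_1,\dots$, with consecutive loops at bounded pointwise distance. For $p$ large enough, $\gamma_s$ is one fixed constant loop for all $s\ge\lfloor M/4\rfloor$.

Let $z$ be a grid point at distance $s\le M/4$ from the boundary. Give it the value $\gamma_s(z')$, where $z'$ is a boundary vertex nearest to the radial projection of $z$ from the centre. Give all other points the constant value. Radial projection is uniformly Lipschitz on this collar, so adjacent values are at bounded distance. ∎

**Proposition 3.2.** *There are bracketings $D(a,b)\in\mathcal B(a,b)$, for $(a,b)\in\mathbb Z^2$, such that changing $a$ or $b$ by one changes $D(a,b)$ by a bounded $\partial$-distance.*

*Proof.* Put $M=2^\mu$ and $k=5\mu+c+4$. Fix $\mu\ge1$ so large that
$$M\ge(4c(k+4)+8)^p.$$
Suppose $D$ is defined on $\{0,\dots,n\}^2$, with adjacent values at distance at most $k$. We construct a family $D'$ on $\{0,\dots,Mn\}^2$ with the same bound $k$.

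*Step 1: slowing down.* We first construct
$$E(\alpha,\beta)\in\mathcal B(\lfloor\alpha/M\rfloor,\lceil\beta/M\rceil),\qquad 0\le\alpha,\beta\le Mn,$$
with adjacent values at distance at most $c+4$. Set $E(Ma,Mb)=D(a,b)$.

On the interior of an edge or square of the coarse grid, the required interval $I$ of letters is constant. On its boundary, at most two end letters of $I$ are missing. We *complete* a boundary value by attaching the missing letters at the root. This moves it by at most $2$.

On a coarse edge, join the completed endpoint values by Lemma 3.1(a), using at most $c(k+4)$ steps. Pad this path with stationary steps to define $E$ at the interior points of the edge.

Around a coarse square, the completed values now form a loop with steps of size at most $10$. At most $4c(k+4)+8$ steps are nonzero. Lemma 3.1(b) supplies the values of $E$ inside the square.

*Step 2: grouping letters.* Let block $i$ be the perfectly balanced bracketing of $e_{Mi},\dots,e_{Mi+M-1}$. Given $\alpha<\beta$, substitute blocks for letters in $E(\alpha+M,\beta-M)$. Take this bracketing to be empty if its argument is outside the grid. This convention creates no jumps, since $E(Mn,\cdot)$ and $E(\cdot,0)$ are empty.

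The result covers the blocks strictly between those containing $e_\alpha$ and $e_{\beta-1}$. Cover the rest of $[\alpha,\beta)$ by maximal dyadic intervals of length at most $M$, and give each its perfectly balanced bracketing. There are at most $2\mu$ such intervals. Let $D'(\alpha,\beta)$ be any bracketing of the resulting list of at most $2\mu+1$ terms.

Its non-letter subterms are of three kinds:

- the balanced bracketings of all dyadic subintervals of $[\alpha,\beta)$ of lengths $2,4,\dots,M$;
- the subterms coming from non-letter subterms of $E$;
- at most $2\mu$ others.

A unit change in $\alpha$ or $\beta$ changes these sets by at most $\mu$, $c+4$ and $4\mu$ elements, respectively. The total is at most $k$.

Starting with the trivial case $n=1$, we obtain families on arbitrarily large squares. Translate the indices so that these squares exhaust $\mathbb Z^2$. Each $\mathcal B(a,b)$ is finite, so a diagonal subsequence gives the result. ∎

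An *indexed list* is a list $L=(A_a,\dots,A_{b-1})$ of charts with disjoint images, together with its consecutive integer indices.

**Corollary 3.3.** *Every indexed list $L$ has a bracketing $\langle L\rangle$, with set of added nodes $\Delta(L)$, such that:*

- **(D1)** *Deleting the first or last entry, while keeping the other indices, changes $\Delta(L)$ by $O(1)$ elements. In particular, only $O(1)$ added nodes lie above either end entry.*
- **(D2)** *Whenever $A_{3i},A_{3i+1},A_{3i+2}$ all occur, some bracketing of these three entries is a nonstandard member of $\Delta(L)$.*

*Proof.* The products $(A\,B)$ and $(B\,C)$ cannot both be standard, since then $B=[u1]=[v0]$. So every triple has a nonstandard bracketing. Choose one, depending only on the triple. Substitute the $i$-th complete triple for $e_i$ in $D$, and attach the at most four remaining entries at the root. ∎

## 4. Bracketing a stack

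Corollary 3.3 requires indices that stay fixed as the list changes. The lists in our combing have no natural indices of this kind. We divide each list among boundedly many systems of indices.

A *finite tree* $y$ is a nonempty finite set of nodes of a chart, closed under parents and siblings. Its members are its *vertices*. List them in *postorder*: left subtree, right subtree, root.

For a vertex $v$, consider the vertices up to and including $v$ in postorder. Those maximal under ancestry, read from left to right, form the *stack*
$$\Lambda(y,v)=(A_1,\dots,A_m).$$
Write $\operatorname{ht}_y(v)=m$. Passing to the next vertex either appends a leaf or replaces the last two entries by their product.

Let $y_0,y_1$ be the subtrees below the root. If $v\in y_0$, then $\Lambda(y,v)=\Lambda(y_0,v)$. If $v\in y_1$, then $\Lambda(y,v)$ is the root of $y_0$ followed by $\Lambda(y_1,v)$.

**Proposition 4.1.** *There are bracketings $B(y,v)$ of $\Lambda(y,v)$, with sets of added nodes $\Theta(y,v)$, such that:*

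- **(S1)** *If $v,v'$ are consecutive, then $|\Theta(y,v)\triangle\Theta(y,v')|=O(1)$.*
- **(S2)** *If $v\in y_i$, then $|\Theta(y,v)\triangle\Theta(y_i,v)|=O(1)$.*
- **(S3)** *Only $O(1)$ added nodes lie above the first or last entry.*
- **(S4)** *For any $q$ consecutive entries, at least $q/3-O(1)$ nonstandard added nodes are products of entries among them.*

*Proof.* **Markers.** Let $y$ have $n$ vertices, and let $\operatorname{pos}(v)\in\{1,\dots,n\}$ denote postorder position. For $j\ge0$, call a set of vertices *$j$-admissible* if its positions lie in $[2^j,n+1-2^j]$ and are pairwise at least $2^j$ apart.

By induction on size, choose for every finite tree a maximal $j$-admissible set $X_j(y)$ containing $X_j(y_0)\cup X_j(y_1)$. This is possible because that union is $j$-admissible in $y$. For a one-vertex tree, the union is taken to be empty.

Stack height is $1$ at the first and last vertices, and changes by $1$ at each step. So, with $m=\operatorname{ht}_y(v)$,
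$$m\le\operatorname{pos}(v)\le n+1-m.\tag{1}$$

**Weights.** For $s\in X_j(y)$, define
$$w(j,s)=\max\Bigl\{0,\ \min\bigl\{2^{j+1}-|\operatorname{pos}(s)-\operatorname{pos}(v)|,\ \ m-2^{j+2},\ \ 2^{j+5}-m\bigr\}\Bigr\}.$$
Positive weights occur for at most three values of $j$, and at most four markers for each $j$. So at most twelve weights are positive.

If $m\ge8$, choose $j$ with $2^{j+3}\le m<2^{j+4}$. By (1) and maximality, some $s\in X_j(y)$ is within $2^j$ positions of $v$. Then $w(j,s)\ge2^j>m/16$.

**Construction.** Order the pairs $(j,s)$ first by $j$ and then by postorder. In that order, allot to each pair the next $16w(j,s)$ entries of the stack, or as many as remain. This exhausts the stack if $m\ge8$.

In the segment allotted to $(j,s)$, give the entry $A_k$ the index
$$k-\operatorname{ht}_y(s).$$
Bracket each segment by Corollary 3.3. Let $B(y,v)$ be the comb of these bracketings and any unallotted entries. This last operation adds $O(1)$ nodes. Properties (S3) and (S4) follow from (D1) and (D2).

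**Proof of (S1).** On passing from $v$ to $v'$, each weight changes by at most $1$, and at most $24$ weights change. So the endpoints of each segment move by $O(1)$. Apart from the last two, the stack entries are unchanged. An unchanged entry keeps its index relative to any given marker.

Thus, for each relevant pair $(j,s)$, its two indexed segments become equal after deleting $O(1)$ entries from their ends. Apply (D1).

**Proof of (S2).** Suppose $(j,s)$ has positive weight for $(y,v)$. Then $\operatorname{ht}_{y_i}(v)\ge m-1\ge2^{j+2}$, and $s$ is within $2^{j+1}$ positions of $v$. By (1) applied to $y_i$, the vertex $s$ lies in $y_i$, in the range of positions allowed for a $j$-admissible set.

The set $X_j(y_i)\cup\{s\}$ is contained in $X_j(y)$, so its positions are pairwise at least $2^j$ apart. It is therefore $j$-admissible in $y_i$, and maximality gives $s\in X_j(y_i)$. Conversely, every marker of $y_i$ is a marker of $y$.

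Hence each weight again changes by at most $1$, and segment endpoints move by $O(1)$. Passing from $y$ to $y_i$ lowers both $k$ and $\operatorname{ht}(s)$ by $i$, so common entries keep their indices. Apply (D1) as before. ∎

## 5. A quasi-geodesic combing of $F$

### The paths

For a word $u$, form the list consisting of $[u]$ followed by the charts $[v1]$, where $v0$ runs through the prefixes of $u$ ending in $0$, longest first. Let $Q(u)$ be the comb on this list. We call these charts *tails*.

The image of $Q(u)$ is the interval from $u0^\infty$ to $1^\infty$, and
$$Q(v01^j)=\bigl([v01^j]\ Q(v1)\bigr).$$
The added nodes of this comb are tails. The only standard tails are $Q(1^k)=Q(1^k0)=[1^k]$.

Call a chart *basic* if it is standard or a tail. Children of basic charts are basic.

For $g\in F$, let $y(g)$ consist of $g$ and the children of all its nonbasic nodes. This is a finite tree. Its leaves, from left to right, have the form
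$$[u_1],\dots,[u_{n-1}],Q(u_n),$$
where we choose $u_n$ as short as possible. The words $u_1,\dots,u_n$ describe consecutive cylinders, starting at $0^\infty$.

The *run* of $g$ maintains a stack and an input $Q(u)$, remembering the word $u$. Initially the stack is empty and $u$ is the empty word. For $i=1,\dots,n$, perform the following moves.

1. **Split.** Replace $u$ by $u0$, repeatedly, until $u=u_i$.
2. **Shift.** Append the $i$-th leaf to the stack. If $i<n$, write $u_i=v01^j$ and change the input to $Q(v1)$. If $i=n$, the input disappears.
3. **Reduce.** While the last two stack entries are siblings in $y(g)$, replace them by their parent.

Step 1 is possible because $u_1$ is a string of zeros and $u_{i+1}$ has the form $v10^l$. Each individual split, shift or reduction takes one unit of time. The shifts and reductions *complete* the vertices of $y(g)$ in postorder.

If $v$ is the last vertex completed by time $t$, and $Q(u)$ is the input at that time, put
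$$\sigma_g(t)=\bigl(B(y(g),v)\ \ Q(u)\bigr)\in F,$$
omitting any absent factor. This path begins at $1$ and reaches $g$ at the end $\ell_g$ of the run. We keep it constant afterwards. Its nodes are given by
$$S(\sigma_g(t))=S(\text{stack})\cup\Theta(y(g),v)\cup S(\text{input})\cup\{\sigma_g(t)\}.\tag{2}$$
A move changes $S(\text{stack})\cup S(\text{input})$ by $O(1)$ elements. By (S1), the path has bounded steps.

### Fellow travelling

Let $g,h$ be neighbours in $F$. Label a split by the word being split, and any other move by the vertex it completes.

The words split in the run of $g$ are exactly those $u$ with $[u]\notin S(g)$. Indeed, they are the proper prefixes of the words in the partition formed by $[u_1],\dots,[u_{n-1}]$ and the list defining $Q(u_n)$. The members of that partition are the maximal standard nodes of $g$, by our choice of $u_n$.

Also, $y(g)$ and $y(h)$ differ in $O(1)$ vertices, and a common vertex has the same subtree in both. So the two runs have the same moves, with $O(1)$ exceptions. In particular,
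$$|\ell_g-\ell_h|=O(1).\tag{3}$$

The common moves occur in the same order. To see this, locate a split at the cut immediately to the left of its cylinder, and a completion at the cut immediately to the right of its image. Moves are ordered by their cuts. At a given cut, completions come first, from smaller to larger images, followed by splits, from larger to smaller cylinders. This rule does not depend on the group element.

Thus a common move occurs at times differing by $O(1)$ in the two runs. Every time in either run is within $O(1)$ of a common move or of the start. It therefore suffices to compare the sets in (2) immediately after a common move.

*Inputs.* These are equal, since the label of a move determines the input that follows it.

*Stacks.* Suppose $Z$ is a node of the stack for $g$, and $Z\in S(h)$. If $Z$ is nonbasic, it is a common vertex already completed for $g$, hence also for $h$. If $Z$ is basic, it is a node of a leaf of $y(h)$. That leaf has been shifted, since $Z$ lies to the left of the input. In both cases, $Z$ is a node of the stack for $h$. By symmetry, the node sets of the stacks differ in at most $d(g,h)$ elements.

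*Added nodes.* If no common vertex has been completed, both stacks have bounded length. Otherwise, let $v$ be the last common vertex completed. By (S1), it suffices to compare $\Theta(y(g),v)$ with $\Theta(y(h),v)$.

Let $z$ be the largest common subtree containing $v$. In either tree, no proper ancestor of the root of $z$ is a common vertex. So $z$ has bounded depth in both. By (S2), both sets differ from $\Theta(z,v)$ in $O(1)$ elements.

Hence $d(\sigma_g(t),\sigma_h(t))=O(1)$ for every $t$, and $\sigma$ is a combing.

### The paths are quasi-geodesics

Let $s<t\le\ell_g$. Suppose there are $a$ splits, $b$ shifts and $r$ reductions between these times. Put $\kappa=d(\sigma_g(s),\sigma_g(t))$.

*Reductions.* They create $r$ distinct nonbasic nodes of $\sigma_g(t)$. None is a node of the stack or input at time $s$. If one belongs to $\Theta$ at time $s$, it must lie above the last stack entry, because its right end is not to the left of the right end of the stack. By (2) and (S3),
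$$r\le\kappa+O(1).$$

*Shifts.* At time $t$, at least $b-r$ consecutive stack entries lie within the image of the input at time $s$. By (S4) and (S3), that image contains at least $(b-r)/3-O(1)$ nonstandard nodes of $\sigma_g(t)$ that miss $1^\infty$. These nodes are nonbasic, whereas every node of $\sigma_g(s)$ within that image is basic. Thus
$$b-r\le3\kappa+O(1).$$

*Splits.* Let $\lambda(t)$ be the length of the list defining the input, keeping its last value after the final shift. Then $\lambda(t)-\lambda(s)\ge a-b$.

The number of nonstandard tails among the nodes of $\sigma_g(t)$ is $\lambda(t)+O(1)$. Indeed, the input, or the leaf $Q(u_n)$ after the final shift, contributes that many. Reductions create no tails, and $\Theta$ contains only $O(1)$ tails by (S3). Thus
$$a-b\le\kappa+O(1).$$

Together these estimates give $t-s=a+b+r=O(\kappa+1)$. This proves Theorem A for $F$.

We need one more property of these paths. Let $m(f)$ be the number of nonstandard nodes of $f$ containing $0^\infty$. Clearly $|m(f)-m(f')|\le d(f,f')$. We have
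$$g=([0^k]\,A)\in F\quad\Longrightarrow\quad m(\sigma_g(t))=O(1)\ \text{ for all }t.\tag{4}$$
Before the first shift, or throughout if $g$ is basic, $\sigma_g(t)$ is a tail and has a standard left child. In the remaining case, $[0^k]$ is the first stack entry until the final move, and (S3) applies.

## 6. Combings of $T$ and $V$

### Opening a tree along a branch

Let $Z$ be a node of $g\in V$, with chain of ancestors $Z=Z_0,Z_1,\dots,Z_r=g$. Let $H_i$ be the sibling of $Z_{i-1}$. In order of increasing $i$, index the left siblings by $-1,-2,\dots$ and the right siblings by $1,2,\dots$.

For $t\ge0$, let $L_t$ and $R_t$ be the bracketings from Corollary 3.3 of the left and right siblings $H_i$ with $i>t$. Put $Z_t=g$ for $t\ge r$, and define
$$U_t(g,Z)=\{L_t,Z_t,R_t\}.$$

**Lemma 6.1.** *We have $d(U_t(g,Z),U_{t+1}(g,Z))=O(1)$. If $Z$ is also a node of $h\in V$, then*
$$d(U_t(g,Z),U_t(h,Z))=O(d(g,h)).$$

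*Proof.* The node set of $U_t(g,Z)$ is obtained from $S(g)$ by removing $Z_{t+1},\dots,Z_r$ and inserting the added nodes of the two lists. The first claim follows from (D1).

The chains above $Z$ in $g$ and $h$ agree up to their highest common node. Each has at most $d(g,h)$ further members. So the corresponding indexed lists agree after deleting at most $d(g,h)$ entries from their outer ends. Apply (D1) again. ∎

### The group $T$

For $g\in T$, let $Z(g)=[0^k]$ be its highest standard node containing $0^\infty$. This node has depth $m(g)$. Using $U_t(g,Z(g))$, define
$$\tau_g(t)=(Z_t\,(R_t\,L_t)),\qquad \rho(g)=\tau_g(0).$$
We have only rebracketed and cyclically permuted a list of nodes of $g$, so $\tau_g(t)\in T$. The element $\rho(g)$ fixes $0^\infty$, so it lies in $F$. Also $\tau_g(t)=g$ for $t\ge m(g)$.

Let $g,h$ be neighbours. If $Z(g)=Z(h)$, then $\tau_g$ and $\tau_h$ fellow travel by Lemma 6.1. Otherwise, $g$ and $h$ share no nonstandard node containing $0^\infty$. Then $m(g),m(h)\le d(g,h)$, and both paths stay within bounded distance of $g$.

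Comb $g$ by following $\sigma_{\rho(g)}$ and then $\tau_g$. By (3), the junction times for neighbours differ by $O(1)$. So this is a combing.

For $t\le m(g)$, we have $m(\tau_g(t))\in\{t,t+1\}$. Thus $\tau_g$ is a uniform quasi-geodesic. It remains to compare points on the two different parts. Let $s\le\ell_{\rho(g)}$ and $t\le m(g)$, and put $\kappa=d(\sigma_{\rho(g)}(s),\tau_g(t))$. By (4), $t\le\kappa+O(1)$. Consequently,
$$\ell_{\rho(g)}-s=O\bigl(d(\sigma_{\rho(g)}(s),\rho(g))+1\bigr)=O(\kappa+t+1)=O(\kappa+1).$$
This proves Theorem A for $T$.

### The group $V$

List all binary words as $w_1,w_2,\dots$ in order of length. Let $P_1=\{[\varnothing]\}$, and obtain $P_{i+1}$ from $P_i$ by replacing $[w_i]$ with its two children.

Put $g_i=g|P_i\in V$. Then $g_1=1$, and $g_i=g$ for large $i$. By Lemma 2.1, $d(g_i,h_i)\le d(g,h)$.

Fix $i$ and put $x=[w_i1]$. Both $g_i$ and $g_{i+1}$ are terms in $P_{i+1}$, and deleting $x$ from either gives the same term. They are equal exactly when $[w_i]$ is a node of $g_{i+1}$.

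For a term $f\in V$ in $P_{i+1}$, the letter $x$ has depth at most $i$. Define a path of forests in two stages:

1. Follow $U_t(f,x)$ for $t=i,i-1,\dots,0$.
2. For $t=0,\dots,i$, take $U_t(f,x)$ with $x$ deleted, and add $x$ as a separate tree.

Each forest has at most four trees. Take their comb, ordered by least points, to get a path $\eta(f)$ in $V$ of duration $2i$. By Lemmas 6.1 and 2.1, these paths are Lipschitz in time and in $f$, uniformly in $i$. The paths $\eta(g_i)$ and $\eta(g_{i+1})$ have the same endpoint.

The $i$-th part of the combing path for $g$ has duration $4i$. If $g_i\ne g_{i+1}$, it is $\eta(g_i)$ followed by the reverse of $\eta(g_{i+1})$. Otherwise it is constant. The whole path is therefore eventually constant at $g$.

For neighbours $g,h$, fellow travelling is immediate unless exactly one of their $i$-th parts was declared constant. Suppose $g_i=g_{i+1}$ and $h_i\ne h_{i+1}$. Then $[w_i]$ and all its ancestors in $g_{i+1}$ are absent from $S(h_{i+1})$. So $x$ has bounded depth in $g_i=g_{i+1}$, and $\eta(g_i)$ stays within bounded distance of $g_i$. The paths $\eta(h_i)$ and $\eta(h_{i+1})$ fellow travel with $\eta(g_i)$, so they also stay near $g_i$. This completes the proof of Theorem A. ∎

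### Proof of Corollary B

The upper bounds follow from Theorem A and Fact 4.

For the lower bounds, take copies of $x_0$ supported in $k+1$ disjoint cylinders. They generate $\mathbb Z^{k+1}\le F$. Send $g\in T$ to the vector of base-two logarithms of the right slopes of $g^{-1}$ at the left endpoints of these cylinders. This map is Lipschitz by the chain rule, and restricts to an isomorphism on our copy of $\mathbb Z^{k+1}$. So $\mathbb Z^{k+1}$ is a Lipschitz retract of both $F$ and $T$. Its $k$-dimensional Dehn function is $n^{(k+1)/k}$, and Fact 5 applies.

In an asymptotic cone with base point $o$, the rescaled combing induces a Lipschitz map $H(x,t)$. It satisfies $H(x,0)=o$, and $H(x,t)=x$ for $t\ge K\operatorname{dist}(o,x)$. Then $H(x,sK\operatorname{dist}(o,x))$, for $0\le s\le1$, is a homotopy from the constant map to the identity. ∎

## 7. Proof of Theorem C

We find large subsets of $V$ that every Lipschitz map to $L^1$ must compress.

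Let $m\ge1$, $q=2^m$ and $n=q^3$. Let $\Omega$ be the set of $m\times n$ matrices over $\mathbb F_2$, and write $X_i$ for column $i$ of $X$. Partition $\mathcal C$ into $n+q$ letters, named $e_1,\dots,e_n$ and $z_b$ for $b\in\mathbb F_2^m$.

For $X\in\Omega$, let *bucket $b$* be the comb on the letters $e_i$ with $X_i=b$, in increasing order of $i$, followed by $z_b$. Let $g_X\in V$ be the comb of the $q$ buckets in a fixed order. Each bucket is a node at a fixed address, so $g_X$ determines $X$. Thus we have $2^{mn}$ distinct elements.

**Lemma 7.1.** *For $a\in\mathbb F_2^m$ and $c\in\mathbb F_2^n$, we have $\operatorname{dist}(g_X,g_{X+ac^{\mathsf T}})=O(n)$, uniformly in $m$.*

*Proof.* Consider the forest consisting of the letters $z_b$ and the combs, in increasing order of $i$, on the nonempty sets
$$\{e_i:X_i=b,\ c_i=\varepsilon\},\qquad b\in\mathbb F_2^m,\ \varepsilon\in\mathbb F_2.$$
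This forest is the same for $X$ and $X+ac^{\mathsf T}$. It suffices to reach a fixed product of its trees from $g_X$ at cost $O(n)$.

Treat the buckets one at a time. First rearrange the current trees so that all except the chosen bucket are joined into one chart. There are at most $3q$ trees, so this costs $O(q^2)$ by Fact 2.

Next, remove the letters $e_i$ from the front of the bucket one at a time. Put each at the front of one of two auxiliary combs, according to $c_i$. Then reverse both auxiliary combs by moving their letters onto two further combs.

Throughout this process, the element is a product of at most six charts. Each move has bounded $d$-length, hence bounded word length. There are $2n$ such moves over all buckets. The rearrangements, including a final one, cost $O(q^3)=O(n)$ in total. ∎

The next inequality is a standard consequence of the spectral gap of the rank-one random walk.

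**Lemma 7.2.** *Let $X,Y,a,c$ be independent and uniform. Every map $\Psi:\Omega\to L^1$ satisfies*
$$\mathbb E\|\Psi(X)-\Psi(Y)\|\le2\,\mathbb E\|\Psi(X)-\Psi(X+ac^{\mathsf T})\|.$$

*Proof.* For $W\in\Omega$, we have $\mathbb E(-1)^{a^{\mathsf T}Wc}=2^{-\operatorname{rank}W}$. So, for real-valued $\psi$, Fourier expansion gives
$$\mathbb E|\psi(X)-\psi(X+ac^{\mathsf T})|^2=2\sum_W(1-2^{-\operatorname{rank}W})|\widehat\psi(W)|^2\ge\tfrac12\,\mathbb E|\psi(X)-\psi(Y)|^2.$$
For $\{0,1\}$-valued functions, the squares can be omitted. Integrating over level sets gives the inequality for real-valued functions. Integrating over the underlying measure space gives it for $L^1$. ∎

Now let $\Phi:V\to L^1$ be Lipschitz. By the two lemmas and Markov's inequality, there are a constant $C_\Phi$, independent of $m$, and a matrix $X^*\in\Omega$ such that
$$\|\Phi(g_Y)-\Phi(g_{X^*})\|\le C_\Phi n\quad\text{for at least }2^{mn-1}\text{ matrices }Y.\tag{5}$$

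Suppose $\varphi:V\to G$ is Lipschitz, and $G$ embeds quasi-isometrically in $L^1$. Apply (5) to the composite. Then $\varphi$ sends at least $2^{mn-1}$ elements into a ball of radius $O(n)$ in $G$. This ball has $2^{O(n)}$ elements, with a constant independent of $m$. Letting $m\to\infty$ shows that the fibres of $\varphi$ have unbounded size.

A coarse embedding between finitely generated groups is Lipschitz and has fibres of bounded size. By Section 2, $F$ and $T$ embed quasi-isometrically in $\ell^1$. This proves the first part of the theorem.

Counting elements of balls in $V$ shows that some $g_Y$ in (5) is at distance at least $\varepsilon mn$ from $g_{X^*}$, for a fixed $\varepsilon>0$. Hence
$$\omega(\varepsilon m8^m)\le C_\Phi8^m\qquad\text{for all }m.$$
By monotonicity, $\omega(r)=O(r/\log r)$. By Fact 2, the $\ell^1$ embedding in Section 2 attains this rate. ∎

## 8. Proof of Theorem D

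Choose a finite presentation of $V$ containing a presentation of $F$ on $x_0,x_1$. Call an edge of the Cayley graph *exceptional* if its label is not $x_0^{\pm1}$ or $x_1^{\pm1}$.

**Lemma 8.1.** *A loop of length $\ell$ with at most $k$ exceptional edges has area $O_k(\ell^2)$.*

*Proof.* Constants in this proof may depend on $k$. By Fact 3, we may assume there is an exceptional edge. Translate the loop to start at $1$, so that every vertex $g$ has $N(g)=O(\ell)$.

For each generator $s$, fix cylinder partitions $\{a_j\}$ and $\{b_j\}$ with $s\circ[b_j]=[a_j]$. An exceptional edge from $g$ to $gs$ then determines boundedly many charts
$$Z_j=g\circ[a_j]=gs\circ[b_j],$$
whose images partition $\mathcal C$. Let $\mathcal J$ be the common refinement of these partitions over all exceptional edges. It has $O(1)$ members, each a union of $O(\ell)$ cylinders.

Each $J\in\mathcal J$ is an interval, and for every vertex $g$ of the loop, $g^{-1}$ maps $J$ increasingly onto an interval. To see this, go around the loop starting with the trivial partition. A nonexceptional edge preserves the property. At an exceptional edge, we subdivide so that $g^{-1}$ maps each piece into one cylinder $a_j$, on which $s^{-1}$ is a prefix replacement. Subdivision preserves the property at earlier vertices.

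Let $K_J$ be the increasing comb on the $O(\ell)$ cylinders making up $J$. For each $Z_j$, let $Z_j'$ be the comb of the charts $K_J$ within its image, ordered as the intervals $Z_j^{-1}(J)$ are ordered. Then $Z_j'=Z_j\circ f_j$ with $f_j\in F$. The charts $Z_j$ and $Z_j'$ are terms in a common set of $O(\ell)$ letters, so $N(f_j)=O(\ell)$.

Write each $f_j$ as a word of length $O(\ell)$ in $x_0,x_1$. Follow these words to change each $Z_j$ into $Z_j'$, simultaneously in $g$ and in $gs$. Each step on either side is a copy of a generator of $F$ in a fixed cylinder. This gives a strip of area $O(\ell)$ from the edge $(g,gs)$ to an edge $(g',g's)$. Its two sides lie in $gF$ and $gsF$.

Do this at every exceptional edge. All the new endpoints are products of the same boundedly many charts $K_J$, so they are at bounded mutual $d$-distance.

Between consecutive new exceptional edges, the modified loop follows a path of length $O(\ell)$ in one coset of $F$. Its endpoints are at bounded distance within that coset. By Fact 3, we can replace it by a bounded path at cost $O(\ell^2)$. The loop that remains has bounded length. ∎

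Now take a loop $1=g_0,g_1,\dots,g_n=1$ in $V$, with $n\ge2$. At most $\sum_t d(g_t,g_{t+1})=O(n)$ standard charts are missing from some $S(g_t)$. So the maximal standard charts common to all the $S(g_t)$ form a partition $P$ with $|P|=O(n)$. Every $g_t$ is a term in $P$.

**Filling among forests.** Let $\mathcal Y$ be the following square complex. Its vertices are the forests of terms that use every letter of $P$ once. An edge splits one non-letter tree into its two children. A square records two such splits in different trees.

Join $\{g_t\}$ to $\{g_{t+1}\}$ by splitting the nodes absent from $g_{t+1}$ and then forming its missing nodes. This takes $O(1)$ edges, so we obtain a loop of length $O(n)$ in $\mathcal Y$.

Order all terms linearly, with terms having more letters coming later. From each forest, take the path to $P$ that splits its non-letter subterms in decreasing order.

Suppose two adjacent forests differ by splitting $Z$. Their paths perform the same splits until $Z$ is reached, and coincide afterwards. They therefore bound a strip of at most $|P|$ squares. So our loop in $\mathcal Y$ has a filling with $O(n^2)$ squares.

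**Returning to $V$.** Number the letters, and let $L=\lceil\log_2(|P|+1)\rceil$. Take a perfectly balanced bracketing with $2^L$ numbered slots. Given a forest $\mathbf A$, place each tree in the slot numbered by its least letter, and omit the empty slots. Call the resulting element $\pi(\mathbf A)\in V$. Note that $\pi(\{g\})=g$.

An edge splitting $(A\,B)$ affects only two slots. The other slots form at most $2L$ dyadic intervals, whose products are unchanged. Group these products into three charts: those before, between and after the two affected slots.

At either end of the edge, this regrouping stays in one coset of $F$ and has $d$-length $O(L)$. The two regrouped elements are products of $A$, $B$ and the same three charts, so they are at bounded distance.

By Fact 1, each edge of $\mathcal Y$ can thus be mapped to a path of length $O(L)$ with $O(1)$ exceptional edges. Fix one such path for each edge. By Lemma 8.1, the image of each square has area $O(L^2)$. The same lemma fills, with area $O(L^2)$, the loop formed by an original edge $(g_t,g_{t+1})$ and the image of its replacement in $\mathcal Y$.

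The total area is $O(n^2L^2)=O(n^2(\log n)^2)$. ∎
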